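\documentclass[11pt,reqno,letterpaper]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\Pm}{\mathcal P^-_p}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Minimal submanifolds and pointwise mean-value formulas]
{Minimal Submanifolds, Singular Solutions of Hessian Equations, and
Pointwise Mean-Value Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Mean-value formulas, viscosity solutions, $k$-Hessian equations,
truncated Laplacians, minimal submanifolds.\\
\indent 2020 {\it Mathematics Subject Classification:} 35J60, 35D40, 35B05, 53A10}

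\begin{abstract}
We determine the smooth singular sets of least dimension for the $k$-Hessian
equation. For $3\le k\le n$, a smooth submanifold of $\R^n$ of dimension at most
$n-k+1$ is locally the singular set of a solution of $\sigma_k(D^2u)=1$ if and
only if it has dimension $n-k+1$ and is minimal. For the solutions that we
construct, the asymptotic mean-value formula fails exactly on this submanifold.
We also classify smooth contact sets of codimension less than $k$, and show that
a Simons cone can be a contact set. For truncated Laplacians, a minimal cone
yields solutions that are not semiconvex and whose mean-value error is of order
arbitrarily close to one.
\end{abstract}

\maketitle

\section{Introduction}

A viscosity solution of the Poisson equation with continuous right-hand side
satisfies the corresponding asymptotic mean-value formula at every point.
Blanc, Charro, Manfredi, and Rossi \cite{BCMR1,BCMR2} found such formulas for a
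large family of fully nonlinear equations. Their formulas hold pointwise for
classical solutions, and in the viscosity sense in general. They ask in
\cite{BCMR2} when a viscosity solution satisfies them pointwise. For the
$p$-Laplacian, the analogous question is the subject of a recent counterexample
\cite{ACP}. In either setting the difficulty lies in understanding the
singularities of solutions.

The main example in \cite{BCMR2} is the $k$-Hessian equation
\begin{equation}\label{eq.k}
\sigma_k(D^2u)=1\qquad\text{in }\Omega\subset\R^n,
\end{equation}
where $\sigma_k$ is the $k$-th elementary symmetric function of the eigenvalues.
Its mean-value formula is
\begin{equation}\label{eq.mvf}
u(x)=\inf_{\substack{A\in\A_k\\ A\le\phi(\eps)I}}\fint_{B_\eps(0)}u(x+Ay)\,dy
-\frac{k\,\eps^2}{2(n+2)}+o(\eps^2)\qquad\text{as }\eps\to0.
\end{equation}
Here $\phi$ is any positive function with
\begin{equation}\label{eq.phi}
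\phi(\eps)\to\infty\quad\text{and}\quad\eps\,\phi(\eps)\to0\qquad\text{as }\eps\to0,
\end{equation}
and $\A_k$ is an explicit set of positive definite matrices such that
\begin{equation}\label{eq.Ak}
\inf_{A\in\A_k}\tr(A^tMA)=k\,\sigma_k(M)^{1/k}
\end{equation}
for all $M$ in the closure of $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$.

For a viscosity solution $u$, let $S(u)$ be its \emph{singular set}, the
complement in $\Omega$ of the largest open set where $u$ is smooth. It can be
nonempty for every $k\ge3$, by examples of Pogorelov \cite{Pog} for $k=n$ and
Urbas \cite{Urbas} in general. For the Monge--Amp\`ere equation, singularities
lie on convex sets where the solution is affine. Caffarelli \cite{Caf} showed
that these sets have dimension less than $n/2$ and that the bound is optimal;
see \cite{Mooney1,Mooney3} for the ways in which they can be assembled. As far as
we know, the singular sets in all earlier examples for \eqref{eq.k} are likewise
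made of flat pieces.

When $k<n$ solutions need not be convex. Our first result says that Pogorelov's
line segment is then replaced by an arbitrary minimal submanifold. Submanifolds
are always smooth, embedded, and without boundary, and \emph{minimal} means that
the mean curvature vector vanishes.

\begin{theorem}\label{thm.singular}
Let $3\le k\le n$, and let $\Sigma\subset\R^n$ be a submanifold through the
origin with $\dim\Sigma\le n-k+1$. The following are equivalent.
\begin{enumerate}
\item There are a ball $B$ centered at the origin and a viscosity solution $u$ of
\eqref{eq.k} in $B$ with $S(u)=\Sigma\cap B$.
\item $\Sigma$ has dimension $n-k+1$ and is minimal near the origin.
\end{enumerate}
\end{theorem}

For instance, every smooth holomorphic curve in $\mathbb C^2=\R^4$ is locally the
singular set of a solution of $\sigma_3(D^2u)=1$. In particular, a nonempty
singular set need not contain a line segment.

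The solutions that we construct are nonnegative and vanish on $\Sigma$. The next
result classifies all smooth contact sets of codimension less than $k$. It is the
$k$-Hessian counterpart, for smooth sets, of Caffarelli's theorem. The restriction
on the codimension is natural, since the zero set of a nonnegative quadratic
solution can be any subspace of codimension at least $k$.

\begin{theorem}\label{thm.contact}
Let $3\le k\le n$, and let $\Sigma$ be a submanifold through the origin of
codimension $m$, with $1\le m\le k-1$. There is a nonnegative viscosity solution
$u$ of \eqref{eq.k} in some ball $B$ centered at the origin with
$\{u=0\}=\Sigma\cap B$ if and only if one of the following holds:
\begin{enumerate}
\item[(a)] $m=k-1$ and $\Sigma$ is minimal near the origin;
\item[(b)] $k/2<m<k-1$ and $\Sigma$ agrees with a linear subspace near the origin.
\end{enumerate}
In both cases $u$ can be chosen so that $S(u)=\Sigma\cap B$,
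\begin{equation}\label{eq.growth}
c\,\dist(x,\Sigma)^{2m/k}\le u(x)\le C\,\dist(x,\Sigma)^{2m/k}
\end{equation}
for some $c,C>0$, and, for every $\phi$ satisfying \eqref{eq.phi}, formula
\eqref{eq.mvf} holds at $x\in B$ if and only if $x\notin\Sigma$.
\end{theorem}

Contact sets can also inherit the singularities of minimal varieties.

\begin{theorem}\label{thm.simons}
There is $N_0$ with the following property. Let $N\ge N_0$, $k\ge5$, and
$n=2N+k-2$. Then there is a nonnegative viscosity solution $u$ of \eqref{eq.k} in
a ball $B$ centered at the origin whose zero set is the intersection of $B$ with
the Simons cone
\[
\Sigma=\big\{(x,y,z)\in\R^N\times\R^N\times\R^{k-2}:\ |x|=|y|,\ z=0\big\}.
\]
Moreover, $\Sigma\cap B\subset S(u)$.
\end{theorem}

The set $\A_k$ is unbounded, and one might expect the pointwise formula to hold
for an infimum over a bounded set of matrices. It does for uniformly elliptic
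equations with constant coefficients and constant right-hand side, since their
solutions are classical by the Evans--Krylov theorem. Consider, however, the
truncated Laplacian
\[
\Pm(D^2u)=\lambda_1(D^2u)+\dots+\lambda_p(D^2u),
\]
the sum of the $p$ smallest eigenvalues, see \cite{BGI,HL1}. By \cite{BCMR2},
solutions of $\Pm(D^2u)=0$ satisfy
\begin{equation}\label{eq.mvf.trunc}
\inf_{A\in\Pi_p}\fint_{B_\eps(0)}u(x+Ay)\,dy-u(x)=o(\eps^2)
\end{equation}
in the viscosity sense, where $\Pi_p$ is the set of orthogonal projections of
rank $p$. Pointwise, almost a full power of $\eps$ can be lost.

\begin{theorem}\label{thm.trunc}
Let $0<\alpha<1$, let $p\ge200/\alpha^2$ be an integer, and let $n=2p-2$. There
are a viscosity solution $u$ of $\Pm(D^2u)=0$ in $B_1\subset\R^n$ and a constant
$c>0$ such that
\begin{equation}\label{eq.trunc.fail}
\inf_{A\in\Pi_p}\fint_{B_\eps(0)}u(Ay)\,dy-u(0)\ge c\,\eps^{1+\alpha}
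\qquad\text{for }0<\eps<1.
\end{equation}
Moreover, there are unit vectors $a,b$ such that
\begin{equation}\label{eq.nonsemi}
u\Big(\frac{\eps a+\eps b}2\Big)-\frac{u(\eps a)+u(\eps b)}2\ge c\,\eps^{1+\alpha}
\qquad\text{for }0<\eps<1.
\end{equation}
In particular, $u$ is neither semiconcave nor semiconvex near the origin.
\end{theorem}

The constructions rest on one mechanism. The restriction of a solution to a
minimal submanifold of the right dimension obeys the maximum principle, a fact
from the work of Harvey and Lawson \cite{HL2}. A subsolution vanishing on the
submanifold therefore forces the solution to vanish there too. The main task is to
find such a subsolution with subquadratic growth. Ours are curved versions of the
functions of Pogorelov and Caffarelli. Regularity away from $\Sigma$ comes from
the interior estimate of Chou and Wang \cite{CW}, used with an auxiliary
comparison function as in Mooney's work \cite{Mooney2}. The same estimate gives a
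barrier principle for $S(u)$ in the spirit of White's theorem on area blow-up sets
\cite{White}. Minimal hypersurfaces also arise in the study of nondifferentiable
solutions of the $\sigma_k$-Loewner--Nirenberg problem \cite{LNX}.

These results do not describe arbitrary singular sets: Theorems
\ref{thm.singular} and \ref{thm.contact} are local and assume that $\Sigma$ is
smooth. We also do not decide whether \eqref{eq.mvf} fails at every singular point
of every solution, or whether solutions of \eqref{eq.k} are always semiconvex.

The paper is organized as follows. Section \ref{sec.prelim} contains definitions
and the maximum principles that we need. In Section \ref{sec.construction} we
construct solutions that are singular along a given submanifold and study their
mean values. In Section \ref{sec.necessary} we prove the necessary conditions in
Theorems \ref{thm.singular} and \ref{thm.contact}. Section \ref{sec.simons} deals
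with the Simons cone, and Section \ref{sec.trunc} with truncated Laplacians.

\section{Preliminaries}\label{sec.prelim}

Until Section \ref{sec.trunc} we write $p=n-k+1$. We use the following standard
facts, see \cite{CNS,Wang}. The cone
$\overline\Gamma_k=\{\sigma_1\ge0,\dots,\sigma_k\ge0\}$ is convex and contains the
positive semi-definite matrices. If $M,M'\in\overline\Gamma_k$, then
$\sigma_k(M+M')\ge\sigma_k(M)$. A matrix in $\overline\Gamma_k$ with $\sigma_k>0$
lies in $\Gamma_k$. Finally,
\begin{equation}\label{eq.trace}
\tr_WM\ge0\qquad\text{if }M\in\overline\Gamma_k\text{ and }\dim W\ge p,
\end{equation}
where $\tr_W$ is the trace of the restriction to the subspace $W$.

A continuous function $u$ is \emph{$k$-convex} if
$D^2\varphi(x)\in\overline\Gamma_k$ whenever $\varphi\in C^2$ touches $u$ from
above at $x$. Its mollifications are then $k$-convex too \cite{TW}. It is a
\emph{viscosity solution} of \eqref{eq.k} if, in addition,
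$\sigma_k(D^2\varphi(x))\ge1$ for all such $\varphi$, and
$\sigma_k(D^2\varphi(x))\le1$ whenever $\varphi$ touches $u$ from below at $x$ and
$D^2\varphi(x)\in\overline\Gamma_k$. By \eqref{eq.trace}, a $k$-convex function
satisfies $\Pm(D^2u)\ge0$ in the viscosity sense.

The Dirichlet problem for \eqref{eq.k} in a ball, with smooth data, has a smooth
$k$-convex solution \cite{CNS}. By comparison with these solutions, the problem
with continuous data has a unique viscosity solution, which is a uniform limit of
smooth ones.

We need two estimates of Chou and Wang for smooth $k$-convex solutions $u$ of
\eqref{eq.k}, see \cite[Theorems 3.2 and 4.1]{CW}. First, $|Du|$ is bounded on
compact subsets in terms of $\sup|u|$ and the distance to the boundary. Second, if
$w$ is smooth and $k$-convex, $w>u$ in a bounded domain $U$, and $w=u$ on
$\partial U$, then
\begin{equation}\label{eq.CW}
(w-u)^4|D^2u|\le C\qquad\text{in }U,
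\end{equation}
where $C$ depends only on $n$, $k$, and bounds for the diameter of $U$ and for the
norms of $u$ and $w$ in $C^1(\overline U)$.

\begin{lemma}\label{lem.regular}
Let $B$ be a ball, let $u\in C(\overline B)$ be a viscosity solution of
\eqref{eq.k}, and let $w\in C(\overline B)$ be $k$-convex with $w\le u$ on
$\partial B$. Then $u$ is smooth in $\{w>u\}$.
\end{lemma}

\begin{proof}
Let $(w-u)(x_0)=4\eta>0$. Choose a smaller concentric ball $B'$ such that
$w<u+\eta$ outside $B'$. Choose a smooth $k$-convex function $\tilde w$ on
$\overline{B'}$ with $|\tilde w-(w-2\eta)|<\eta/2$. Let $u_j\to u$ be smooth
solutions with $|u_j-u|<\eta/2$. Then $\tilde w<u_j$ on $\partial B'$, while
$\tilde w-u_j>\eta/2$ in a fixed neighborhood of $x_0$. The gradients of the $u_j$
are uniformly bounded in $B'$. Applying \eqref{eq.CW} in the components of
$\{\tilde w>u_j\}$, we bound $D^2u_j$ near $x_0$. The equation is then uniformly
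elliptic there, and the Evans--Krylov and Schauder estimates give the result.
\end{proof}

Let $\Sigma$ be a submanifold with second fundamental form $\II$, and let
$d=\dist(\cdot,\Sigma)$. A point $x\notin\Sigma$ close to $\Sigma$ can be written
as $x=\pi+d\nu$, with $\pi\in\Sigma$ and $\nu$ a unit normal at $\pi$. Let
$\kappa_i$ be the eigenvalues of $\langle\II_\pi,\nu\rangle$. Then
\begin{equation}\label{eq.distance}
D^2\Big(\frac{d^2}2\Big)(x)=I\oplus\diag\Big(-\frac{d\kappa_i}{1-d\kappa_i}\Big)
\end{equation}
with respect to the normal and tangent spaces at $\pi$, see \cite{AS}. The next
lemma is a form of the restriction principle in \cite{HL2}. We include its short
proof.

\begin{lemma}\label{lem.restriction}
Let $u$ be continuous and satisfy $\Pm(D^2u)\ge0$ in the viscosity sense near a
$p$-dimensional minimal submanifold $\Sigma$. If $\varphi\in C^2$ and
$\Pm(D^2\varphi)>0$, then $(u+\varphi)|_\Sigma$ has no local maximum.
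\end{lemma}

\begin{proof}
Suppose there is one at $x_0$. After subtracting a small multiple of $|x-x_0|^2$
from $\varphi$, we may assume it is strict. Then $u+\varphi-jd^2$ has local maxima
$x_j\to x_0$ in $\R^n$. At these points
\[
\tr_W\big(jD^2d^2-D^2\varphi\big)\ge0
\]
for every $p$-plane $W$. Take the tangent plane at the point of $\Sigma$ nearest
to $x_j$. Since $t/(1-t)\ge t$ for $t<1$, \eqref{eq.distance} gives
$\tr_WD^2d^2\le-2d\sum\kappa_i=0$. Hence $\tr_WD^2\varphi\le0$, a contradiction.
\end{proof}

We apply this with $\varphi=\eta|x|^2$ and let $\eta\to0$. It follows that if
$\Sigma$ is bounded, $u$ is continuous on $\overline\Sigma$, and $u\le0$ on
$\overline\Sigma\setminus\Sigma$, then $u\le0$ on $\Sigma$.

Suppose now that $\Sigma$ is a closed cone, smooth and minimal away from the
origin, of dimension $p\ge3$. We use $\varphi=\eta(|x|^2-|x|^{-1})$ instead, which
is allowed because $\Pm(D^2(-|x|^{-1}))=(p-3)|x|^{-3}$. For a ball $B$ centered at
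the origin and a subsolution $u\in C(\overline B)$, we obtain
\begin{equation}\label{eq.cone}
u\le0\ \text{ on }\Sigma\cap\partial B\quad\Longrightarrow\quad
u\le0\ \text{ on }\Sigma\cap B.
\end{equation}

\begin{lemma}\label{lem.sub}
Let $B$ be a ball, $\Sigma\subset B$ a relatively closed set, and
$\psi\in C(\overline B)\cap C^2(B\setminus\Sigma)$. Assume that
$D^2\psi\in\Gamma_k$ and $\sigma_k(D^2\psi)>1$ in $B\setminus\Sigma$, and that no
$C^2$ function touches $\psi$ from above at a point of $\Sigma$. If
$u\in C(\overline B)$ is a viscosity solution of \eqref{eq.k} with $u\ge\psi$ on
$\partial B$, then $u\ge\psi$ in $B$.
\end{lemma}

\begin{proof}
Let $u_j\to u$ be smooth solutions. By hypothesis, $\psi-u_j$ has no local maximum
on $\Sigma$. At a local maximum in $B\setminus\Sigma$ we would have
$D^2u_j\ge D^2\psi$, and so $\sigma_k(D^2u_j)>1$. Thus the maximum is attained on
$\partial B$, and we let $j\to\infty$.
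\end{proof}

\section{Solutions with a prescribed singular set}\label{sec.construction}

In this section $\Sigma$ satisfies (a) or (b) in Theorem \ref{thm.contact}. We set
\[
\beta=\frac{2m}k\in(1,2),\qquad \psi_\Lambda(x)=d(x)^\beta\big(1+\Lambda|x|^2\big).
\]
For curved $\Sigma$, the tangential second derivatives of $\psi_\Lambda$ have size
$d^{\beta-1}$ and both signs. They are much larger than the positive term
$2\Lambda d^\beta$ produced by the second factor. Minimality cancels their first
order contribution to $\sigma_k$, and the next contribution is bounded
independently of $\Lambda$.

\begin{lemma}\label{lem.barrier}
There are $c_0,\Lambda_0>0$ such that for each $\Lambda\ge\Lambda_0$ there is
$r>0$ for which
\[
D^2\psi_\Lambda\in\Gamma_k\quad\text{and}\quad
\tfrac12c_0\Lambda^{k-m}\le\sigma_k(D^2\psi_\Lambda)\le2c_0\Lambda^{k-m}
\qquad\text{in }B_r\setminus\Sigma.
\]
\end{lemma}

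\begin{proof}
Write $\chi=1+\Lambda|x|^2$ and $M=d^{2-\beta}D^2\psi_\Lambda$. Then
\[
M=\beta\chi\Big(D^2\frac{d^2}2+(\beta-2)\,\nu\otimes\nu\Big)
+\beta d\,(\nu\otimes D\chi+D\chi\otimes\nu)+2\Lambda d^2I.
\]
Fix $\Lambda$ and let $x\to0$, so that $\chi\to1$ and $D\chi\to0$. Use an
orthonormal basis made of $\nu$, the other normal directions, and the principal
directions. By \eqref{eq.distance},
\[
M=\begin{pmatrix}Q+o(1)&o(d)\\ o(d)&T\end{pmatrix},
\]
where
\[
Q=\beta\diag(\beta-1,1,\dots,1),\qquad
T=\diag\Big(2\Lambda d^2-\beta\chi\frac{d\kappa_i}{1-d\kappa_i}\Big).
\]
For $j\le m$ we have $\sigma_j(M)\to\sigma_j(Q)>0$. For $j>m$ we write
$\sigma_j(M)$ as the sum of the principal minors of order $j$.

In case (b), $T=2\Lambda d^2I$. Factoring $d$ out of each tangential row and
column gives
\[
\sigma_{m+l}(M)=d^{2l}\Big(\binom{n-m}{l}(2\Lambda)^l\det Q+o(1)\Big),
\qquad1\le l\le k-m.
\]

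In case (a), only $j=k=m+1$ remains. The minors with exactly one tangential index
all contain the full normal block. Their sum is
\[
\big(\det Q+o(1)\big)\tr T+o(d^2).
\]
Since $\sum\kappa_i=0$,
\[
\tr T=d^2\Big(2p\Lambda-\beta\sum\kappa_i^2+o(1)\Big).
\]
The minors with two tangential indices are bounded by $(C+o(1))d^2$, where $C$
depends only on $n$, $k$, and the curvature of $\Sigma$. The remaining minors are
$O(d^3)$. Therefore, for a larger $C$ that is still independent of $\Lambda$,
\[
\big|d^{-2}\sigma_k(M)-2p\Lambda\det Q\big|\le C+o(1).
\]

In both cases $\sigma_k(D^2\psi_\Lambda)=d^{-2(k-m)}\sigma_k(M)$ by the choice of
$\beta$. The lemma follows with $c_0=2^{k-m}\binom{n-m}{k-m}\det Q$.
\end{proof}

\begin{proposition}\label{prop.existence}
There is a viscosity solution of \eqref{eq.k} in a ball $B$ centered at the origin
that satisfies \eqref{eq.growth} and $S(u)=\Sigma\cap B$.
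\end{proposition}

\begin{proof}
Choose $a>0$, and then $\Lambda_1\ge\Lambda_0$, so that
\[
2c_0a^k\Lambda_0^{k-m}<1<\tfrac12c_0(a/2)^k\Lambda_1^{k-m}.
\]
Set $w=a\psi_{\Lambda_0}$ and $\psi=\frac a2\psi_{\Lambda_1}$. In a sufficiently
small ball $B$ we have $\psi\le w$. In $B\setminus\Sigma$, both Hessians lie in
$\Gamma_k$ and
\[
\sigma_k(D^2w)<1<\sigma_k(D^2\psi).
\]
Since $\beta<2$, neither function can be touched from above at a point of $\Sigma$
by a $C^2$ function. In particular, $w$ is $k$-convex in $B$.

Let $u$ solve \eqref{eq.k} with $u=w$ on $\partial B$. Lemma \ref{lem.sub} gives
$u\ge\psi$. Lemma \ref{lem.restriction} gives $u\le0$ on $\Sigma\cap B$; in case
(b) we apply it to the $p$-planes contained in $\Sigma$. Thus $u=w$ on the
boundary of $B\setminus\Sigma$. The function $u-w$ has no local maximum in
$B\setminus\Sigma$, because $\sigma_k(D^2w)<1$ there. Hence
\[
\psi\le u<w\qquad\text{in }B\setminus\Sigma.
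\]
This proves \eqref{eq.growth}, which implies $\Sigma\cap B\subset S(u)$. By Lemma
\ref{lem.regular}, $u$ is smooth in $B\setminus\Sigma$.
\end{proof}

Formula \eqref{eq.mvf} holds wherever $u$ is smooth, by \cite{BCMR2}. The next
lemma shows that it fails at every point of $\Sigma\cap B$. This completes the
sufficiency parts of Theorems \ref{thm.singular} and \ref{thm.contact}.

\begin{lemma}\label{lem.failure}
Let $u$ satisfy \eqref{eq.growth}, let $x\in\Sigma\cap B$, and let $\phi$ satisfy
\eqref{eq.phi}. There is $c>0$ such that, for all small $\eps$,
\[
\frac1{\eps^2}\inf_{\substack{A\in\A_k\\ A\le\phi(\eps)I}}
\fint_{B_\eps(0)}\big(u(x+Ay)-u(x)\big)\,dy\ge c\,\big(\eps\phi(\eps)\big)^{\beta-2}.
\]
In particular, the left-hand side tends to $+\infty$.
\end{lemma}

\begin{proof}
Let $a_1\le\dots\le a_n\le\phi(\eps)$ be the eigenvalues of $A\in\A_k$. Apply
\eqref{eq.Ak} to the matrix $\diag(a_1^{-2},\dots,a_k^{-2},0,\dots,0)$, written in
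an eigenbasis of $A$. This gives $a_1\cdots a_k\ge1$, and therefore
\begin{equation}\label{eq.am}
a_m\ge\phi(\eps)^{-(k-m)/m}.
\end{equation}
The eigenvectors for $a_m,\dots,a_n$ span a space of dimension $n-m+1$. It
contains a unit vector $e$ normal to $\Sigma$ at $x$. Put
$y_0=\frac12\eps a_mA^{-1}e$, so that $|y_0|\le\eps/2$.

Writing $\Sigma$ as a graph over its tangent space at $x$, we find a smooth
function $h$ that vanishes on $\Sigma$ and has $Dh(x)=e$. In a neighborhood of $x$
independent of $e$, it satisfies $\partial_eh\ge1/2$ and $|h|\le2d$. For small
$\eps$, the ellipsoid $x+AB_\eps(0)$ lies in this neighborhood, by \eqref{eq.phi}.
Thus, for $y\in B_{\eps/2}(0)$,
\[
d(x+Ay)+d\big(x+A(y+y_0)\big)\ge\frac{\eps a_m}8.
\]
Integrating in $y$ and using \eqref{eq.growth} and \eqref{eq.am}, we get
\[
\fint_{B_\eps(0)}u(x+Ay)\,dy\ge c\,(\eps a_m)^\beta\ge c\,\eps^\beta\phi(\eps)^{\beta-2}.
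\]
Since $u(x)=0$, this is the assertion.
\end{proof}

\section{Necessary conditions}\label{sec.necessary}

\subsection{Singular sets}
The following barrier principle holds for every solution, with no assumption on
its singular set.

\begin{lemma}\label{lem.principle}
Let $u$ be a viscosity solution of \eqref{eq.k}, let $x_0\in S(u)$, and let
$\varphi$ be smooth with $D^2\varphi(x_0)\in\Gamma_k$. Then $\varphi|_{S(u)}$ does
not have a local maximum at $x_0$.
\end{lemma}

\begin{proof}
Suppose it does. Subtract a small multiple of $|x-x_0|^2$ and add a constant. We
then find a ball $B\Subset\Omega$ centered at $x_0$ such that
\[
D^2\varphi\in\Gamma_k\ \text{ in }\overline B,\qquad\varphi(x_0)>0,\qquad
\varphi<0\ \text{ on }S(u)\cap\partial B.
\]
The compact set $\partial B\cap\{\varphi\ge0\}$ does not meet $S(u)$. Hence there
is a nonnegative $\zeta\in C_c^\infty(\Omega\setminus S(u))$ with
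$\zeta\ge\varphi$ on $\partial B$. Let
\[
w=u+\eta(\varphi-\zeta).
\]
Outside the support of $\zeta$, this function is $k$-convex because
$\overline\Gamma_k$ is a convex cone. On the support of $\zeta$, the Hessian of
$u$ ranges in a compact subset of $\Gamma_k$. So $w$ is $k$-convex in $B$ for
small $\eta>0$. Since $w\le u$ on $\partial B$ and $w(x_0)>u(x_0)$, Lemma
\ref{lem.regular} gives $x_0\notin S(u)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.singular}]
It remains to prove that (1) implies (2). Let $m\ge k-1$ be the codimension of
$\Sigma$, and let $x_0\in\Sigma\cap B$.

If $m\ge k$, take $\varphi=\Lambda d^2-|x-x_0|^2$. For each $j\le k$, the leading
term of $\sigma_j(D^2\varphi(x_0))$ as $\Lambda\to\infty$ is
$\binom mj(2\Lambda)^j$. So $D^2\varphi(x_0)\in\Gamma_k$ for large $\Lambda$,
contrary to Lemma \ref{lem.principle}. Thus $m=k-1$.

Suppose that the mean curvature vector $H$ at $x_0$ is not zero. Choose a smooth
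$h$ that vanishes on $\Sigma$ and has $Dh(x_0)=-H$. With $W=T_{x_0}\Sigma$, we have
\[
0=\Delta_\Sigma h(x_0)=\tr_WD^2h(x_0)-|H|^2.
\]
Take $\varphi=\Lambda d^2+h$, which is constant on $\Sigma$. As before,
$\sigma_j(D^2\varphi(x_0))>0$ for $j\le m$ and large $\Lambda$. Moreover,
\[
\sigma_k(D^2\varphi(x_0))=(2\Lambda)^m|H|^2+O(\Lambda^{m-1})>0.
\]
This again contradicts Lemma \ref{lem.principle}.
\end{proof}

\subsection{Contact sets}
The restriction on the curvature uses only $k$-convexity.

\begin{lemma}\label{lem.curvature}
Let $u\ge0$ be $k$-convex, and suppose that its zero set is a submanifold $\Sigma$
of dimension at least $p$. Then $\tr_W\II=0$ for every $p$-plane $W$ tangent to
$\Sigma$.
\end{lemma}

\begin{proof}
Work at the origin, and let $V$ and $V^\perp$ be the tangent and normal spaces
there. The dilated submanifold $\eta^{-1}\Sigma$ is, over the ball of radius two
in $V$, the graph of
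\[
\Phi_\eta(t)=\frac\eta2\,\II(t,t)+O(\eta^2),
\]
with the error measured in $C^3$. Let $D$ be the unit ball in $W\subset V$. The
linearization at zero of the minimal surface system for maps $D\to V^\perp$ is the
Laplacian. By the implicit function theorem in $C^{2,1/2}(\overline D)$, for small
$\eta$ there is a solution
\[
v_\eta=\eta h+O(\eta^2),\qquad v_\eta=\Phi_\eta\ \text{ on }\partial D.
\]
Here $h$ is the harmonic extension of $\frac12\II(t,t)|_{\partial D}$, so that
$h(0)=\frac1{2p}\tr_W\II$.

The function $u(\eta\,\cdot)$ vanishes on the boundary of the graph of $v_\eta$.
By Lemma \ref{lem.restriction}, it vanishes on the whole graph. This graph
therefore lies in $\eta^{-1}\Sigma$, and so $v_\eta(0)=\Phi_\eta(0)=0$. Letting
$\eta\to0$ gives $h(0)=0$.
\end{proof}

The restriction on the dimension uses the right-hand side of the equation.

\begin{lemma}\label{lem.dimension}
Let $k\ge3$ and $1\le m\le k/2$. A nonnegative viscosity solution of \eqref{eq.k}
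cannot vanish on a nonempty relatively open subset of a subspace of codimension
$m$.
\end{lemma}

\begin{proof}
Write $x=(x',x'')\in\R^m\times\R^{n-m}$ and $d=|x'|$. After translating and
rescaling quadratically, we may assume that $u$ is defined near the cylinder
$\{d\le2,\ |x''|\le2\}$ and vanishes where $d=0$.

We first bound $u/d$. Let $M>0$ be an upper bound for $u$ in the cylinder. For
$|x_0''|\le1$, consider
\[
b=M\big(|x''-x_0''|^2+n(4d-d^2)\big).
\]
Then $b\ge u$ on the boundary of the cylinder and where $d=0$. Where $d>0$, the
trace of $D^2b$ on the span of $\R^{n-m}$ and $x'$ is negative. By
\eqref{eq.trace}, $u-b$ has no local maximum there. So $u\le b$, and
\[
u\le Ld\quad\text{for }d\le2,\ |x''|\le1,\qquad L=4nM.
\]

Set $K=L+1$, $g=u/d-K|x''|^2$, and
\[
a=\limsup_{t\to0}\ \max\{g:\ d=t,\ |x''|\le1\}\in[0,L].
\]
Choose points $x_j$ with $|x_j''|\le1$, $d_j=|x_j'|\to0$, and $g(x_j)\to a$. Fix
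$\eta\in(0,1)$ and maximize
\[
g-\eta\,(d/d_j-1)^2\qquad\text{over }\{|d/d_j-1|\le1/2,\ |x''|\le1\}.
\]
The maximum values $a_j$ tend to $a$. On the boundary of this set, the function is
at most $\max\{-1,\ a-\eta/4+o(1)\}$. Thus, for large $j$, the function
\[
\varphi=d\big(a_j+K|x''|^2+\eta\,(d/d_j-1)^2\big)
\]
touches $u$ from above at an interior point.

At that point $D^2\varphi$ is block diagonal. It has the eigenvalue
$\varphi_d/d\le C/d$ with multiplicity $m-1$, the eigenvalue $2Kd$ with
multiplicity $n-m-1$, and the block
\[
E=\begin{pmatrix}\varphi_{dd}&2K|x''|\\2K|x''|&2Kd\end{pmatrix},
\qquad|\varphi_{dd}|\le\frac{C\eta}d.
\]
The constants do not depend on $j$ or $\eta$. Let
$R=(C/d)I_{m-1}\oplus2Kd\,I_{n-m-1}$. Then $D^2\varphi\le R\oplus E$,
$\det E\le C\eta$, and $0\le\sigma_i(R)\le Cd^{\,i-2(m-1)}$ for every $i$.
Consequently,
\begin{align*}
1\le\sigma_k(D^2\varphi)
&\le\sigma_k(R)+(\tr E)\,\sigma_{k-1}(R)+(\det E)\,\sigma_{k-2}(R)\\
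&\le C(d^2+\eta)\,d^{\,k-2m}.
\end{align*}
Since $k\ge2m$, this is impossible for small $\eta$ and large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.contact}]
Only necessity remains. If $m=k-1$, Lemma \ref{lem.curvature} says that $\Sigma$
is minimal. If $m<k-1$, then $\dim\Sigma>p$. A symmetric form on a space of
dimension greater than $p$, whose trace vanishes on every $p$-plane, is zero. So
$\II=0$ and $\Sigma$ is flat near the origin. Lemma \ref{lem.dimension} then gives
$m>k/2$.
\end{proof}

\section{A contact set with a conical singularity}\label{sec.simons}

We now prove Theorem \ref{thm.simons}. The curvature of the cone is unbounded, so
we replace the distance function by a polynomial that is very flat at the vertex.
Write $X=(x,y)\in\R^{2N}$ and
\[
F(X)=\big(|x|^2-|y|^2\big)|X|^{10},\qquad Z=F\,D^2F,\qquad
Y=\tfrac1{10}\,DF\otimes DF+Z.
\]

\begin{lemma}\label{lem.Y}
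There is $N_0$ such that, for $N\ge N_0$ and $k\ge3$, we have
$Y\oplus\frac1{20}I_{k-2}\in\overline\Gamma_k$ whenever $|X|$ is small enough.
\end{lemma}

\begin{proof}
First let $|X|=1$ and $t=F(X)\in[-1,1]$. Direct computation gives
\[
|DF|^2=4+140t^2,\qquad\Delta F=(20N+120)\,t.
\]
The matrix $D^2F$ has the eigenvalues $10t\pm2$, each with multiplicity $N-1$. The
remaining $2\times2$ block is the Hessian of
$f(r,s)=(r^2-s^2)(r^2+s^2)^5$ at $(|x|,|y|)$. The polynomial
$\langle D^2f\,Df,Df\rangle$ is even in $r$ and in $s$, and changes sign when they
are exchanged. It is therefore divisible by $r^2-s^2$. Thus, for an absolute
constant $C$,
\[
|\langle D^2F\,DF,DF\rangle|\le C|t|,\qquad|D^2F|^2\le2N(4+100t^2)+C.
\]
It follows that
\begin{align*}
2\sigma_2(Y)&=\frac t5\big(|DF|^2\Delta F-\langle D^2F\,DF,DF\rangle\big)
+t^2\big((\Delta F)^2-|D^2F|^2\big)\\
&\ge t^2\big(16N+400N^2t^2-8N-200Nt^2-2C\big)\\
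&\ge t^2(8N-2C).
\end{align*}
Take $N_0\ge2$ with $8N_0>2C$, and fix $N\ge N_0$. By homogeneity, there is $c>0$
such that, for all $X$,
\[
\sigma_2(Y)\ge c|Z|^2,\qquad\sigma_1(Y)\ge|Y|.
\]
The second inequality follows from $\sigma_1(Y)\ge0$ and $\sigma_2(Y)\ge0$.

Since $Y-Z$ has rank at most one, for $i\ge3$ we have
\[
|\sigma_i(Y)|\le C_N\big(|DF|^2+|Z|\big)|Z|^{i-1}\le o(1)\,\sigma_2(Y)
\qquad\text{as }X\to0.
\]
Also $\sigma_2(Y)\le o(1)\,\sigma_1(Y)$ and $\sigma_1(Y)\to0$. Now expand
\[
\sigma_j\big(Y\oplus\tfrac1{20}I_{k-2}\big)
=\sum_i\binom{k-2}{j-i}20^{\,i-j}\sigma_i(Y).
\]
The first term in this sum is $i=0$ if $j\le k-2$, is $i=1$ if $j=k-1$, and is
$i=2$ if $j=k$. In each case it is nonnegative and dominates the other terms for
small $|X|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.simons}]
Let $\beta=6/5$ and
\[
\rho=\big(F^2+|z|^2\big)^{1/2},\qquad\chi=1+|X|^2,\qquad\psi=\chi\rho^\beta.
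\]
The zero set of $\psi$ is $\Sigma$. Denote by $I_X$ and $I_z$ the projections onto
the two groups of variables, and let $G=DF\otimes DF+I_z$. Where $\rho>0$,
\[
D^2\rho^\beta=\beta\rho^{\beta-2}\Big(G+Z-\tfrac45\,D\rho\otimes D\rho\Big),
\qquad D\rho\otimes D\rho\le G.
\]
By the Cauchy--Schwarz inequality, the mixed terms in $D^2\psi$ satisfy
\[
\beta\rho^{\beta-1}(D\rho\otimes D\chi+D\chi\otimes D\rho)
\ge-\tfrac1{10}\beta\chi\rho^{\beta-2}D\rho\otimes D\rho-48|X|^2\rho^\beta I_X.
\]
Since $D^2\chi=2I_X$, for small $|X|$ we obtain
\begin{align*}
D^2\psi&\ge\beta\chi\rho^{\beta-2}\Big(\tfrac1{10}G+Z+\rho^2I_X\Big)\\
&=\beta\chi\rho^{\beta-2}\Big[\big(Y+\tfrac1{20}I_z\big)
+\big(\rho^2I_X+\tfrac1{20}I_z\big)\Big].
\end{align*}
The first matrix in brackets lies in $\overline\Gamma_k$, by Lemma \ref{lem.Y}.
The second is positive definite and has $\sigma_k\ge20^{2-k}\rho^4$. Let $B$ be a
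small ball centered at the origin, in which $\rho\le1$. Then $D^2\psi\in\Gamma_k$
in $B\setminus\Sigma$ and, because $k\ge5$,
\[
\sigma_k(D^2\psi)\ge20^{2-k}\rho^{4-4k/5}\ge20^{2-k}.
\]
Since $\psi\ge|z|^{6/5}$, no $C^2$ function touches $\psi$ from above at a point
of $\Sigma$.

Let $u$ solve \eqref{eq.k} with $u=20\psi$ on $\partial B$. By Lemma
\ref{lem.sub}, $u\ge20\psi$ in $B$. The cone $\Sigma$ is smooth and minimal away
from the origin, and has dimension $2N-1=p\ge3$. By \eqref{eq.cone}, $u=0$ on
$\Sigma\cap B$. So this is the zero set of $u$. The bound $u\ge20|z|^{6/5}$ shows
that all its points are singular.
\end{proof}

\section{Truncated Laplacians}\label{sec.trunc}

In this section $p=N+1$ and $n=2N$. We identify $\R^n$ with the space of
$2\times N$ matrices $X$, with rows $x,y\in\R^N$ and singular values
$s_1\ge s_2\ge0$. Let
\[
\Sigma=\{X:\ \operatorname{rank}X\le1\}=\{s_2=0\}.
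\]
Away from the origin, this cone is a connected submanifold of dimension $N+1=p$.
It is well known to be minimal. Indeed, up to a rotation of the rows, a point of
$\Sigma$ has the form $(x,0)$. The reflection $(x,y)\mapsto(x,-y)$ fixes that
point, preserves $\Sigma$, and acts as $-I$ on the normal space. So the mean
curvature vector vanishes there.

For $0<\alpha<1$, set $\beta=1+\alpha/2$ and
\[
\psi(X)=\frac{(s_1s_2)^\beta}{|X|}=\frac{|x\wedge y|^\beta}{|X|},\qquad\psi(0)=0.
\]
This function is continuous and homogeneous of degree $1+\alpha$, and it vanishes
exactly on $\Sigma$.

\begin{lemma}\label{lem.rankone}
If $p\ge200/\alpha^2$, then $\Pm(D^2\psi)\ge0$ in $\R^n$ in the viscosity sense.
\end{lemma}

\begin{proof}
A test function touching $\psi$ from above at a point of $\Sigma$ has a local
minimum there, so its Hessian is nonnegative. Outside $\Sigma$ the function $\psi$
is smooth. By homogeneity and continuity, it suffices to consider points with
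$|X|=1$ and $s_1>s_2>0$. Write $J=s_1s_2$.

The Hessian of a function $f(s_1,s_2)$ of the singular values has the following
eigenvalues: the numbers $f_{s_i}/s_i$, each with multiplicity $N-2$; the two
numbers $(f_{s_1}\pm f_{s_2})/(s_1\pm s_2)$; and the two eigenvalues of $D^2f$.
For $D^2\psi/\psi$, these are
\[
a=\frac\beta{s_1^2}-1,\qquad b=\frac\beta{s_2^2}-1,\qquad c_\pm=\pm\frac\beta J-1,
\]
and the eigenvalues $\mu_-\le\mu_+$ of
\[
M=g\otimes g-\beta\diag(s_1^{-2},s_2^{-2})-I+2\,s\otimes s,
\]
where $s=(s_1,s_2)$ and $g_i=\beta/s_i-s_i$. Note that $b\ge a\ge\alpha/2$.

Put $E=24/\alpha=12/(\beta-1)$. We claim that
\begin{equation}\label{eq.mu}
\mu_-\ge-E,\qquad\mu_+\ge\frac\beta J-E.
\end{equation}
Let $v\in\R^2$ be a unit vector, and let $t=v_2/s_2$. Since $s_1^2\ge1/2$ and
$\beta\le3/2$, we can write $\langle g,v\rangle=\beta t+e$ with $e^2\le10$.
Minimizing in $t$ gives
\[
\langle Mv,v\rangle\ge(\beta t+e)^2-\beta t^2-4\ge-\frac{e^2}{\beta-1}-4\ge-E.
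\]
For the second inequality in \eqref{eq.mu}, we use
\[
\mu_+\ge M_{22}\ge\frac{\beta(\beta-1)}{s_2^2}-4
\]
together with
\[
\frac\beta J\le\frac{\sqrt2\,\beta}{s_2}
\le\frac{\beta(\beta-1)}{s_2^2}+\frac\beta{2(\beta-1)}.
\]

Call $c_+$, $\mu_+$, and the $N-2$ copies of $b$ the \emph{large} eigenvalues.
There are $N$ of them. Each is at least $\beta/J-E$, by \eqref{eq.mu} and
$s_2^2\le J$. Every eigenvalue other than $c_-$ is at least $-E$.

Now select any $N+1$ of the $2N$ eigenvalues. The selection contains a large one,
and at least $N-3$ copies of $a$ or $b$. If it contains $c_-$, pair $c_-$ with a
large eigenvalue; the pair has sum at least $-E-1$. Among the others, at least
$N-4$ are copies of $a$ or $b$, and at most three are not. So the sum of the
selection is at least
\[
(N-4)\frac\alpha2-4E-1\ge(N-4)\frac\alpha2-\frac{97}\alpha\ge0.
\]
The same bound holds, without the pairing, if $c_-$ is not selected.
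\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.trunc}]
The Dirichlet problem for $\Pm(D^2u)=0$ in a ball, with continuous data, has a
unique continuous viscosity solution, and the comparison principle holds
\cite{HL1}. Let $u$ be the solution in $B_1$ with boundary values $\psi$. Lemma
\ref{lem.rankone} and \eqref{eq.cone} give
\[
u\ge\psi\ \text{ in }B_1,\qquad u=0\ \text{ on }\Sigma\cap B_1.
\]

No $p$-dimensional subspace $W$ is contained in $\Sigma$. Otherwise
$W\setminus\{0\}$ would be open and closed in the connected manifold
$\Sigma\setminus\{0\}$, and $\Sigma$ would be a subspace. Thus
$\fint_{B_1(0)}\psi(Ay)\,dy$ is positive for every $A\in\Pi_p$. By compactness of
$\Pi_p$, it is bounded below by some $c>0$. The homogeneity of $\psi$ now gives
\eqref{eq.trunc.fail}, so \eqref{eq.mvf.trunc} fails at the origin.

Finally, take $a=(e_1,0)$ and $b=(0,e_2)$. Both lie in $\Sigma$, and their
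midpoint does not. Hence the left-hand side of \eqref{eq.nonsemi} is at least
$\eps^{1+\alpha}\psi\big(\frac{a+b}2\big)$, with $\psi\big(\frac{a+b}2\big)>0$.
\end{proof}

\end{document}
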